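# Sumsets of large spectra: the optimal exponent, and the Hosseini–Lovett conjecture in bounded torsion

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hosseini and Lovett showed that every subset $A$ of a finite abelian group $G$ has a subset of relative density $1/C$ whose $\varepsilon$-spectrum has a sumset of size at most $C|G|^{1+\delta}/|A|$. Their constant $C$ is doubly exponential in $1/\delta$. We make it polynomial in $1/\delta$, and show that the optimal relative density is $\delta^{(1+o(1))\log_2(1/\varepsilon)}$. In groups of bounded exponent we also prove their conjecture that the spectrum can be given doubling $|G|^\delta$ without changing $\varepsilon$. The same method gives the approximate duality conjecture in $\mathbb F_2^n$ up to a factor $\log n$ in the exponent.

## 1. Introduction

Let $G$ be a finite abelian group. For a probability measure $\mu$ on $G$, put
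$$\widehat\mu(\gamma)=\sum_x\mu(x)\gamma(x),\qquad \operatorname{Spec}_\varepsilon(\mu)=\{\gamma\in\widehat G:|\widehat\mu(\gamma)|\ge\varepsilon\}.$$
For nonempty $A\subseteq G$, let $\mu_A$ be its uniform measure and write $\operatorname{Spec}_\varepsilon(A)=\operatorname{Spec}_\varepsilon(\mu_A)$. Throughout,
$$0<\varepsilon,\delta\le\tfrac12,\qquad t=\log_2(1/\varepsilon),$$
and logarithms without a subscript are natural.

### Previous results

Let $|A|\ge|G|^\alpha$, with $\delta<\alpha<1/2$. The main theorem of Hosseini and Lovett [HL, Theorem 1.2] gives $A'\subseteq A$ such that $S=\operatorname{Spec}_\varepsilon(A')$ satisfies
$$|A'|\ge |A|/C,\qquad |S+S|\le C|G|^{1-\alpha+\delta},\qquad C=\exp\big((1/\varepsilon)^{O(1/\delta)}\big).\tag{1}$$
They conjectured [HL, Conjecture 1.4] that for some $C=C(\varepsilon,\delta)$ one can even arrange
$$|A'|\ge|A|/C,\qquad |S+S|\le C|G|^\delta|S|.\tag{2}$$
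They proved (2) only after replacing $\varepsilon$ by a threshold that depends on $A$ and may be much smaller, and with $C$ triply exponential in $1/\delta$ [HL, Theorem 1.3]. To my knowledge these are the best previous results, and (2) was open even in $\mathbb F_2^n$.

### New results

**Theorem 1.** Let $A$ be a nonempty subset of any finite abelian group $G$, and let $N=|G|/|A|$. There is $A'\subseteq A$ such that $S=\operatorname{Spec}_\varepsilon(A')$ satisfies
$$|A'|\ge(\delta/2)^{\,t+\log_2t+7}|A|,\qquad |S+S|\le(2/\delta)^{O(\varepsilon^{-2}t^4)}N^{1+\delta}.$$

Since $N^{1+\delta}\le|G|^{1-\alpha+\delta}$, both losses in (1) become polynomial in $1/\delta$. Taking $\delta=1/\log(8N)$ gives $|S+S|\le N(\log 8N)^{O_\varepsilon(1)}$, on a subset of relative density $(\log 8N)^{-O(t)}$.

The density exponent is optimal up to an additive $2\log_2t+10$, whatever constant is allowed in the sumset bound.

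**Theorem 2.** Suppose that $w=\lfloor t-\log_2t\rfloor-2\ge1$ and $\delta\le1/(8w)$. For every $C$ there are $G=\mathbb F_2^m$ and $A\subseteq G$, with $|A|=|G|^\alpha$ and $\delta<\alpha<1/2$, such that the following holds. If $A'\subseteq A$ and $S=\operatorname{Spec}_\varepsilon(A')$ has $|S+S|\le C|G|^{1-\alpha+\delta}$, then $|A'|\le2(8w\delta)^w|A|$.

In the remaining results, $rG=0$ for a fixed integer $r\ge2$, and $b=1+\lceil\log_2(r-1)\rceil$. Thus $b=1$ over $\mathbb F_2$. The next theorem proves (2) for these groups, in a stronger form.

**Theorem 3.** Suppose $rG=0$ and $A\subseteq G$ is nonempty. There is a coset $x+V$ of a subgroup such that $A'=A\cap(x+V)$ has $|A'|\ge|A|/C$, where
$$\log C\ll_r(t/\delta)^2\log^{2b}(2t/\delta),$$
and $S=\operatorname{Spec}_\varepsilon(A')$ is a union of at most $|G|^\delta$ cosets of $V^\perp$. In particular, the $k$-fold sumset of $S$ has size at most $|G|^{(k-1)\delta}|S|$ for every $k$.

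I do not prove (2) with a constant independent of $r$. That case of the conjecture remains open.

Call $\mu$ **$\kappa$-spread** if $\mu(x+V)\le[G:V]^{-\kappa}$ for every subgroup $V$ and every $x$. Theorem 3 follows from the fact that spread measures have small spectra.

**Theorem 4.** Suppose $rG=0$, $n\ge\max(3,\log|G|)$ and $1/n\le\kappa\le1$. If $\mu$ is $\kappa$-spread, then
$$\log|\operatorname{Spec}_\varepsilon(\mu)|\ll_r t\cdot\min\Big(\kappa^{-1}\log^{b+1}n,\ \sqrt{n/\kappa}\,\log^b(3\kappa n)\Big).$$

**Corollary 5 (approximate duality).** Suppose $rG=0$ and $n=\max(3,\log|G|)$. Let $A\subseteq G$ and $B\subseteq\widehat G$ satisfy $|\mathbb E_{x\in A,\gamma\in B}\gamma(x)|\ge\varepsilon$. Then $\gamma(x)$ is constant on some $A'\times B'\subseteq A\times B$ with
$$\frac{|A'|}{|A|},\ \frac{|B'|}{|B|}\ge\exp\Big(-O_r\Big(\sqrt{nt\log^{b+1}n}\Big)\Big).$$

Over $\mathbb F_2$ this is $\exp(-O(\sqrt{nt}\log n))$, and the conjectured bound is $\exp(-O(\sqrt{nt}))$; see [Lo]. The best earlier bound I know, even for small fixed $\varepsilon$, is $\exp(-O(n/\log n))$. It is due to Ben-Sasson, Lovett and Ron-Zewi [BLR] (see [BDL] for other moduli), and was made unconditional by [GGMT1, GGMT2].

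Besides standard facts, the proofs use three published results, each stated where it is needed: the uniform convexity of $L^s$, the entropic polynomial Freiman–Ruzsa theorem, and the entropic Balog–Szemerédi–Gowers lemma.

## 2. Proof of Theorem 1

Set
$$\eta=\frac1{2t},\quad s=1+\eta,\quad p=1+2\eta,\quad \theta=\frac{\varepsilon^2\eta^3}{100},\quad \omega=\frac{\varepsilon\eta}4,$$
so that $1<s<p\le2$. For nonempty $B\subseteq A$, write $\beta(B)=|B|/|A|$ and $\|F\|_B=(\mathbb E_{x\in B}|F(x)|^s)^{1/s}$.

The uniform convexity inequality [BCL] states that
$$\|F+H\|_B^2+\|F-H\|_B^2\ge2\|F\|_B^2+2(s-1)\|H\|_B^2.$$
Hence $v\mapsto\|F_2+v(F_1-F_2)\|_B^2-\eta v^2\|F_1-F_2\|_B^2$ is midpoint convex and continuous, so it is convex. For $0\le v\le1$ this gives
$$\eta v(1-v)\|F_1-F_2\|_B^2\le v\|F_1\|_B^2+(1-v)\|F_2\|_B^2-\|vF_1+(1-v)F_2\|_B^2.\tag{3}$$

For $0<\rho\le1$, let $R(\rho)$ be the largest size of a set
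$$\{\gamma\in\widehat G:\ \beta(B)^{1/p}\,|\mathbb E_B\,g\gamma|\ge\rho\},$$
where $\emptyset\ne B\subseteq A$ and $g:B\to\mathbb C$ satisfies $|g|\le1$. Parseval's identity gives $\sum_\gamma|\mathbb E_B\,g\gamma|^2\le N/\beta(B)$. Since $p\le2$,
$$1\le R(\rho)\le N/\rho^2.\tag{4}$$

**Lemma 6.** For each $0<\rho\le1$ there is $B\subseteq A$ with $\beta(B)\ge\rho^p$ such that $S=\operatorname{Spec}_\varepsilon(B)$ satisfies
$$|S+S|\le3\rho^{-1/\theta}\,\frac{R(\omega\rho)^2}{R(\rho)}.$$

The final count of representations below comes from [HL, Lemma 2.3]. One extremal choice and a reciprocal weight replace their regularity iteration.

*Proof.* Let $\Gamma_0$ be a set of size $R(\rho)$, witnessed by $B_0$ and $g_0$. For $\gamma\in\Gamma_0$ choose $c_\gamma$ of modulus one with $c_\gamma\mathbb E_{B_0}g_0\gamma>0$. For nonempty $\Gamma\subseteq\Gamma_0$ put $F_\Gamma=\mathbb E_{\gamma\in\Gamma}c_\gamma\gamma$. Choose nonempty $B\subseteq A$ and $\Gamma\subseteq\Gamma_0$ maximizing
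$$\beta(B)^{1/p}\,(|\Gamma|/|\Gamma_0|)^\theta\,\|F_\Gamma\|_B.$$
Write $F=F_\Gamma$ and $f=\|F\|_B$. The value at $(B_0,\Gamma_0)$ is at least $\rho$, and each of the three factors is at most one. Therefore
$$\beta(B)\ge\rho^p,\qquad|\Gamma|\ge\rho^{1/\theta}R(\rho),\qquad\beta(B)^{1/p}f\ge\rho.\tag{5}$$

*A lower bound for $|F|$.* Put $u=1-s/p\in[\eta/2,1)$. The set $B$ maximizes $|B|^{-u}\sum_B|F|^s$. If $|B|\ge2$, compare it with $B\setminus\{x\}$ and use $(1-1/|B|)^u\le1-u/|B|$. This gives $|F(x)|^s\ge uf^s$, which also holds when $|B|=1$. Thus
$$|F(x)|\ge\eta f/2\qquad(x\in B).\tag{6}$$

*Stability of $F$.* We claim that
$$\|F_{\Gamma_1}-F\|_B\le\omega f\quad\text{whenever }\Gamma_1\subseteq\Gamma\text{ and }|\Gamma_1|\ge|\Gamma|/3.\tag{7}$$
Let $v=|\Gamma_1|/|\Gamma|$; we may assume $v<1$. Put $F_1=F_{\Gamma_1}$ and $F_2=F_{\Gamma\setminus\Gamma_1}$. Maximality gives $\|F_1\|_B\le v^{-\theta}f$ and $\|F_2\|_B\le(1-v)^{-\theta}f$. So the right side of (3) is at most
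$$\big(v^{1-2\theta}+(1-v)^{1-2\theta}-1\big)f^2\le(4^\theta-1)f^2\le3\theta f^2.$$
Since $F_1-F=(1-v)(F_1-F_2)$ and $(1-v)/v\le2$, we get $\|F_1-F\|_B^2\le6\theta f^2/\eta\le\omega^2f^2$.

*Counting.* Put $g=\eta f/(2F)$ on $B$, and $T=\{\chi:|\mathbb E_B\,g\chi|\ge\omega f\}$. By (6), $|g|\le1$. Hence $|T|\le R(\omega\rho)$ by (5).

Fix $\xi\in S$, and let $\Gamma_1=\{\gamma\in\Gamma:\gamma+\xi\notin T\}$. If $|\Gamma_1|\ge|\Gamma|/3$, then (7) gives the contradiction
$$2\omega f\le|\mathbb E_B\,gF\xi|\le|\mathbb E_B\,gF_{\Gamma_1}\xi|+\omega f<2\omega f.$$
So for any $\xi_1,\xi_2\in S$, at least $|\Gamma|/3$ elements $\gamma\in\Gamma$ have both $\gamma+\xi_1$ and $\gamma+\xi_2$ in $T$. Every element of $S-S$ thus has at least $|\Gamma|/3$ representations as a difference of two elements of $T$. Since $S=-S$, we obtain $|S+S|\le3|T|^2/|\Gamma|$. Now apply (5). ∎

*Proof of Theorem 1.* Let $k=\lceil\log_2(1+1/\delta)\rceil$ and $N_*=N\omega^{-2k}$. For $0\le j\le k$ put $D_j=\log(N_*/R(\omega^j))$. By (4), $0\le D_j\le\log N_*$, so
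$$\sum_{j<k}2^j(D_j-2D_{j+1})=D_0-2^kD_k\le\log N_*.$$
The weights $2^j$ sum to at least $1/\delta$. Hence some $j<k$ has $D_j-2D_{j+1}\le\delta\log N_*$, that is,
$$R(\omega^{j+1})^2/R(\omega^j)\le N_*^{1+\delta}.$$
Let $A'$ be the set given by Lemma 6 for $\rho=\omega^j$. Then
$$|S+S|\le3\omega^{-k/\theta-3k}N^{1+\delta}\le(2/\delta)^{O(\varepsilon^{-2}t^4)}N^{1+\delta}.$$
Also $|A'|\ge\omega^{pj}|A|$, where $j\le\log_2(2/\delta)$ and
$$p\log_2(1/\omega)=(1+1/t)(t+\log_2t+3)\le t+\log_2t+7.\qquad∎$$

## 3. Proof of Theorem 2

Let $M=\lfloor1/(2w\delta)\rfloor\ge4$, and let $q$ be a large power of two. Let $G$ be the additive group of $w\times M$ matrices over $\mathbb F_q$. Let $A$ consist of the matrices with exactly one nonzero entry in each row.

Then $|A|=(M(q-1))^w\ge q^w$. Also $\alpha\to1/M$ as $q\to\infty$, so $\delta<\alpha<1/2$ for large $q$. Since $|G|^\delta\le q^{1/2}$,
$$C|G|^{1-\alpha+\delta}\le Cq^{1/2-w}|G|.\tag{8}$$

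Suppose $|A'|>2(8w\delta)^w|A|$, so that $|A'|>2^{w+1}M^{-w}|A|$. The positions of the nonzero entries of a uniform element of $A'$ define a probability measure $\pi$ on $[M]^w$. Every atom of $\pi$ has mass less than $2^{-w-1}$.

We construct boxes $P=\prod P_i$ and $Q=\prod Q_i$. Start with $P=Q=[M]^w$ and treat the coordinates in order. At step $i$, let $m_i$ be a median of the $i$th coordinate under $\pi$ conditioned on $P$. Restricting this coordinate to either $[1,m_i]$ or $[m_i,M]$ keeps at least half the mass of $P$. One of the two intervals also keeps at least half the mass of $Q$. Take it as $Q_i$, and take the other as $P_i$. At the end, $\pi(P),\pi(Q)\ge2^{-w}$ and $P_i\cap Q_i=\{m_i\}$ for all $i$.

The set $P\setminus\{(m_1,\dots,m_w)\}$ has mass at least $2^{-w-1}$. So for some $i$, deleting $m_i$ from $P_i$ leaves a box of mass at least $2^{-w-1}/w\ge2\varepsilon$. Make this deletion.

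Let $G_P$ be the subgroup of matrices whose $i$th row is supported on $P_i$ for every $i$, and define $G_Q$ similarly. Then $|G_P\cap G_Q|=q^{w-1}$. By orthogonality,
$$\mathbb E_{\gamma\in G_P^\perp}\widehat{\mu_{A'}}(\gamma)=\pi(P)\ge2\varepsilon.$$
Hence $|S\cap G_P^\perp|\ge\varepsilon|G_P^\perp|$, and likewise for $Q$. It follows that
$$|S+S|\ge\varepsilon^2\frac{|G_P^\perp||G_Q^\perp|}{|G_P^\perp\cap G_Q^\perp|}=\varepsilon^2|(G_P\cap G_Q)^\perp|=\varepsilon^2q^{1-w}|G|.$$
For large $q$ this exceeds (8). ∎

## 4. Two entropy lemmas

From now on $rG=0$, $n\ge\max(3,\log|G|)$, and implied constants may depend on $r$. We write $H$ for entropy, $I$ for mutual information and $\mathrm{KL}$ for relative entropy. For a subgroup $V$, let $\pi_V:G\to G/V$ be the quotient map and let $U_V$ be uniform on $V$. The Ruzsa distance is
$$d[Y;Y']=H(Y-Y')-\tfrac12H(Y)-\tfrac12H(Y'),$$
computed with independent copies. We use two known results.

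**PFR** [GGMT2, Theorem 1.3]. *There is $K_r\ge1$ such that for any $G$-valued $Y,Y'$, some subgroup $V$ has $d[Y;U_V]\le K_r\,d[Y;Y']$.*

**BSG** [GGMT1, Lemma A.2]. *For any jointly distributed $G$-valued $Y_1,Y_2$, with $Z=Y_1+Y_2$,*
$$\mathbb E_{z\sim Z}\,d[(Y_1|Z=z);(Y_2|Z=z)]\le3I(Y_1;Y_2)+2H(Z)-H(Y_1)-H(Y_2).$$

If $Y$ has law $\nu$, define the nonnegative quantities
$$h_V(\nu)=H(\pi_VY),\qquad g_V(\nu)=\log|V|-H(Y|\pi_VY),\qquad\sigma(\nu)=H(\nu*\nu)-H(\nu).$$
Directly from the definitions,
$$H(\nu)=\log|V|+h_V-g_V,\qquad2d[Y;U_V]=h_V+g_V,\qquad\sigma(\nu)=d[Y;-Y].\tag{9}$$

A **polarization step** replaces $\nu$ by a random law $\nu'$, as follows. Take independent $Y_1,Y_2\sim\nu$ and put $Z=Y_1+Y_2$. With probability $1/2$, let $\nu'$ be the law of $Z$. Otherwise sample $z\sim Z$, and let $\nu'$ be the law of $Y_1$ given $Z=z$.

This is Arıkan's process [Ar], and sums and fibres are also the basic moves in [GGMT1]. Square-root potentials like the one below are standard in polar coding. PFR was applied to polarization for Reed–Muller codes in [ASSV].

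**Lemma 7.** There is $c=c(r)>0$ such that the law $\nu_J$ obtained from any $\nu$ by $J$ polarization steps satisfies $\mathbb E\,\sigma(\nu_J)\le ne^{-cJ}$.

*Proof.* Let $\Phi(\nu)=\min_V\big(\sqrt{h_V(\nu)}+\sqrt{g_V(\nu)}\big)$. Taking $V=0$ shows that $\Phi\le\sqrt n$. Since $H(\nu*\nu)\le2h_V+\log|V|$, we have $\sigma\le h_V+g_V$ for every $V$. Together with PFR and (9), this gives
$$\sigma\le\Phi^2\le4K_r\sigma.\tag{10}$$

Fix $V$ attaining $\Phi=\Phi(\nu)$. Write $h,g$ for the values of $h_V,g_V$ at $\nu$, and $h',g'$ for their values at $\nu'$. The chain rule gives $\mathbb EH(\nu')=H(\nu)$ and
$$2\,\mathbb Eh'=H(\pi_VZ)+H(\pi_VY_1|Z)\le H(\pi_VZ,\pi_VY_1)=2h.$$
By (9), also $\mathbb Eg'\le g$.

We claim that $\mathbb E\Phi(\nu')\le(1-c)\Phi$ with $c=(48K_r)^{-2}$. This is immediate if $\Phi=0$, so assume $\Phi>0$. On the sum branch, (9) gives $(h'-h)-(g'-g)=\sigma(\nu)$. So one of the two quantities $h,g$, call it $y$, satisfies
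$$|y'-y|\ge\Phi^2/(8K_r)$$
on that branch. The branch has probability $1/2$ and $\mathbb Ey'\le y$, so $y'\le2y$ there. In particular $0<y\le\Phi^2$, and on the sum branch $|\sqrt{y'}-\sqrt y|\ge\Phi/(24K_r)$. Therefore
$$\mathbb E\sqrt{y'}=\frac{y+\mathbb Ey'-\mathbb E(\sqrt{y'}-\sqrt y)^2}{2\sqrt y}\le\sqrt y-c\Phi.$$
By Jensen's inequality, the square root of the other quantity does not increase in expectation. This proves the claim.

Iterating and using (10), we get $\mathbb E\sigma(\nu_J)\le\sqrt n\,\mathbb E\Phi(\nu_J)\le ne^{-cJ}$. ∎

The next lemma is in the spirit of the entropy proof of Chang's lemma [IMR].

**Lemma 8.** Let $X,Y$ be $G$-valued. Suppose that for every $x$ in the support of $X$, the law of $Y$ given $X=x$ is invariant under translation by $x$. Put $a=I(X;Y)$. Then every subgroup $V$ lies in a subgroup $V'$ with
$$\mathbb P(X\in V')\ge\tfrac12,\qquad\log[V':V]\le4(\log r)\,e^{4a}H(\pi_VY).$$

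*Proof.* Let $E$ be the set of $x$ in the support of $X$ with $\mathrm{KL}\big((Y|X=x)\,\|\,Y\big)\le2a$. By Markov's inequality, $\mathbb P(X\in E)\ge1/2$. Starting from $V_0=V$, choose $x_i\in E\setminus V_{i-1}$ and put $V_i=V_{i-1}+\langle x_i\rangle$, until $V'=V_k$ contains $E$. Then $[V':V]\le r^k$ and
$$H(\pi_VY)\ge\sum_{i=1}^kH(\pi_{V_{i-1}}Y\mid\pi_{V_i}Y).$$
It suffices to show that each summand is at least $e^{-4a}/4$.

Work in $G/V_{i-1}$. Let $x\ne0$ be the image of $x_i$. Let $P$ and $Q$ be the images of the laws of $Y$ and of $(Y|X=x_i)$. Then $\mathrm{KL}(Q\|P)\le2a$ and $Q(y+x)=Q(y)$. Jensen's inequality gives
$$\sum_y\sqrt{P(y)P(y+x)}\ge\exp\Big(\mathbb E_{y\sim Q}\log\frac{\sqrt{P(y)P(y+x)}}{Q(y)}\Big)=e^{-\mathrm{KL}(Q\|P)}\ge e^{-2a}.$$

Now let $\nu$ be any probability measure on a coset of $\langle x\rangle$, with largest atom at $y_0$. Separating the term $y=y_0$ and applying Cauchy–Schwarz to the others,
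$$\sum_y\sqrt{\nu(y)\nu(y+x)}\le2\sqrt{1-\nu(y_0)}\le2\sqrt{H(\nu)}.$$
Apply this to $P$ conditioned on each coset, and average. By concavity of the square root, $e^{-2a}\le2\sqrt{H(\pi_{V_{i-1}}Y\mid\pi_{V_i}Y)}$. ∎

## 5. Proof of Theorem 4

Let $\lambda$ be the law of the difference of two independent samples from $\mu$. It is symmetric and $\kappa$-spread. For $X$ taking values in the support of $\lambda$, and any finite-valued $W$, put
$$D(X|W)=\mathbb E\log\frac1{\lambda(X)}-H(X|W)=\mathbb E_{w\sim W}\,\mathrm{KL}\big((X|W=w)\,\|\,\lambda\big)\ge0.$$
Thus $D(X|W,T)=D(X|W)+I(X;T|W)$. If $T_1,T_2$ are conditionally independent given $(X,W)$, then
$$I(X;T_1,T_2|W)\le I(X;T_1|W)+I(X;T_2|W),\tag{11}$$
and hence
$$D(X|W,T_1,T_2)\le D(X|W,T_1)+D(X|W,T_2).\tag{12}$$

A **system** is a triple $(X,Y,W)$, with $X,W$ as above and $Y$ taking values in $G$. Its **deficiency** and its **$\ell$-cost** are
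$$\Delta=\log|G|-H(Y|X,W),\qquad a_\ell=\max_{u\in\{0,\dots,\ell\}}D(X\mid W,\,Y+uX).$$
The system is **invariant** if the law of $Y$ given $(X,W)=(x,w)$ is always invariant under translation by $x$. In this section, $Y_1,Y_2$ denote conditionally independent copies of $Y$ given $(X,W)$, and $Z=Y_1+Y_2$.

We bound deficiency in terms of cost, first for invariant systems and then for all systems. We then apply the bound to the convolution powers of $\mu$. The main point is that polarizing $Y$ conditionally on $X$ preserves invariance and deficiency, and does not increase $I(X;Y|W)$. So $J$ steps lose only a factor $O(J)$ in cost, rather than $2^J$.

### 5.1 Invariant systems

Put $\tau=\min(\sqrt{\kappa n},\log n)\ge1$.

**Proposition 9.** An invariant system with $D(X|W,Y)\le a$ has $\Delta\ll(\tau/\kappa)(a+1)$.

*Proof.* **Step 1: polarize.** Initially $D(X|W)\le a$ and $I(X;Y|W)\le a$.

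The systems $(X,Z,W)$ and $(X,Y_1,(W,Z))$ are both invariant. Indeed, if $\nu$ is invariant under translation by $x$, then so are $\nu*\nu$ and $y\mapsto\nu(y)\nu(z-y)$. The chain rule and (11) give
$$H(Z|X,W)+H(Y_1|X,W,Z)=2H(Y|X,W),\tag{13}$$
$$I(X;Z|W)+I(X;Y_1|W,Z)\le2I(X;Y|W).\tag{14}$$

Choose one of these two systems by an independent fair coin, and append the coin to the third component. The resulting system is invariant. By (13), it has the same deficiency. By (14), $I(X;Y|W)$ has not increased, and $D(X|W)$ has increased by $\frac12I(X;Z|W)\le a$. The conditional law of $Y$ given $(X,W)$ has undergone exactly one polarization step.

Do this $J=\lceil\tau/c\rceil$ times, and call the result $(X,Y,W)$ again. By Lemma 7,
$$I(X;Y|W)\le a,\qquad D(X|W)\le(J+1)a,\qquad H(Z|X,W)-H(Y|X,W)\le ne^{-\tau}.\tag{15}$$

**Step 2: find subgroups.** Let $W^*=(W,Z)$ and $\mathcal E=a+ne^{-\tau}$. The system $(X,Y_1,W^*)$ is invariant. For each value $w$ of $W^*$, put
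$$D_w=\mathrm{KL}\big((X|W^*=w)\,\|\,\lambda\big),\qquad I_w=I(X;Y_1|W^*=w).$$
Expectations below are over $w\sim W^*$. By (14) and (15),
$$\mathbb ED_w\le(J+3)a\ll\tau a,\qquad\mathbb EI_w\le2a.\tag{16}$$

Data processing gives $I(Y_1;Y_2|W)\le I(X;Y|W)\le a$. Also, (14) and (15) give $H(Z|W)-H(Y|W)\le2a+ne^{-\tau}$. Applying BSG for each value of $W$ and averaging,
$$\mathbb E\,d[(Y_1|W^*=w);(Y_2|W^*=w)]\le7\mathcal E.$$
By PFR and (9), there are subgroups $V_w$ with
$$\mathbb E(h_w+g_w)\ll\mathcal E,\tag{17}$$
where $h_w,g_w$ are the values of $h_{V_w},g_{V_w}$ at the law of $(Y_1|W^*=w)$.

Let $k_w=\log[G:V_w]$. By (9), $\log|V_w|\le H(Y_1|W^*=w)+g_w$. Moreover $H(Y_1|W^*)\le H(Y|W)\le H(Y|X,W)+a$. Therefore
$$\Delta\le\mathbb Ek_w+O(\mathcal E).\tag{18}$$

**Step 3: use spreadness.** Suppose first that $\tau=\log n$, so that $\mathcal E=a+1$. Condition on $W^*=w$. By invariance, $Y_1+X$ and $Y_1$ have the same law, so $H(\pi_{V_w}X)\le2h_w$. Data processing and spreadness give
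$$D_w\ge\mathrm{KL}(\pi_{V_w}X\,\|\,\pi_{V_w}\lambda)\ge\kappa k_w-2h_w.$$
The proposition now follows from (16)–(18).

Suppose instead that $\tau=\sqrt{\kappa n}<\log n$, so that $\tau/\kappa=n/\tau$. Conditionally on $W^*=w$, Lemma 8 gives a subgroup $V_w'\supseteq V_w$ that contains $X$ with probability at least $1/2$. Data processing for this event gives
$$D_w\ge\tfrac12\log\frac1{\lambda(V_w')}-\log2\ge\frac\kappa2\log[G:V_w']-\log2.$$
Together with the index bound in Lemma 8, this yields
$$k_w\ll(D_w+1)/\kappa+e^{4I_w}h_w.$$
Use this bound when $I_w\le\tau/8$. Otherwise use $k_w\le n\le8nI_w/\tau$. By (16)–(18),
$$\Delta\ll\frac\tau\kappa(a+1)+e^{\tau/2}(a+ne^{-\tau})+\frac{na}\tau.$$
Since $e^{\tau/2}\le\sqrt n\le n/\tau$ and $ne^{-\tau/2}\le n/\tau$, the right side is $O((\tau/\kappa)(a+1))$. ∎

### 5.2 Removing invariance

Let $\Theta$ be either $\kappa^{-1}\log n$ or $\sqrt{n/\kappa}$. In both cases $\Theta\ge\tau/\kappa\ge1$. Put $L=\lceil\log_2(2+n/\Theta)\rceil$.

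**Proposition 10.** There is $K$ with $\Theta\le K\ll\Theta L^{b-1}$ such that every system satisfies $\Delta\le K(a_1+1)$.

*Proof.* Let $\mathcal P(\ell,K)$ be the statement that every system satisfies $\Delta\le K(a_\ell+1)$.

First let $\ell=2^{b-1}\ge r-1$. Given a system, take $U$ independent and uniform on $\{0,\dots,r-1\}$. Since $rX=0$, the system $(X,Y+UX,W)$ is invariant. Its deficiency is at least $\Delta-\log r$, and
$$D(X|W,Y+UX)\le D(X|W,Y+UX,U)\le a_\ell.$$
So Proposition 9 gives $\mathcal P(2^{b-1},K_0)$ for some $\Theta\le K_0\ll\Theta$.

It remains to show that for $K\ge\Theta$, the statement $\mathcal P(2\ell,K)$ implies $\mathcal P(\ell,2LK)$. Given a system $\mathcal S=(X,Y,W)$, define
$$\mathcal S^+=(X,Z,W),\qquad\mathcal S^-=\big(X,Y_1,(W,Z+\ell X)\big).$$
Each $Z+uX$ with $0\le u\le2\ell$ is a sum $(Y_1+u_1X)+(Y_2+u_2X)$ with $0\le u_1,u_2\le\ell$. For $0\le u\le\ell$, the pairs $(Y_1+uX,\,Z+\ell X)$ and $(Y_1+uX,\,Y_2+(\ell-u)X)$ determine each other. Hence (12) and the identity (13) give
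$$a_{2\ell}(\mathcal S^+)\le2a_\ell(\mathcal S),\qquad a_\ell(\mathcal S^-)\le2a_\ell(\mathcal S),\qquad\Delta(\mathcal S^+)+\Delta(\mathcal S^-)=2\Delta(\mathcal S).$$

Put $\mathcal S_0=\mathcal S$, $\mathcal S_{j+1}=\mathcal S_j^-$ and $a=a_\ell(\mathcal S)$. Applying $\mathcal P(2\ell,K)$ to each $\mathcal S_j^+$,
$$\begin{aligned}\Delta(\mathcal S)&=2^{-L}\Delta(\mathcal S_L)+\sum_{j<L}2^{-j-1}\Delta(\mathcal S_j^+)\\&\le\Theta+\sum_{j<L}2^{-j-1}K(2^{j+1}a+1)\le2LK(a+1).\end{aligned}$$
Using this implication $b-1$ times proves the proposition. ∎

### 5.3 Convolution powers

For $m\ge0$ put
$$z_m=\sum_y\mu^{*m}(y)^2,\qquad\Lambda_m=\log(|G|z_m).$$
Then $\Lambda_0=\log|G|\le n$. For $m\ge1$, Parseval's identity gives $\Lambda_m=\log\sum_\gamma|\widehat\mu(\gamma)|^{2m}$.

Fix $m\ge0$ and write $\psi=\mu^{*m}$. Take $W$ constant, and let $(X,Y)$ have the law
$$P(x,y)=\frac{\lambda(x)\psi(y)\psi(y+x)}{z_{m+1}}.$$
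This is a probability measure, because the numerator sums to $\sum_y(\mu*\psi)(y)^2$. It is preserved by $(x,y)\mapsto(-x,y+x)$. Hence $Y$ and $Y+X$ have the same law, and $D(X|Y+X)=D(X|Y)$. Writing $P_Y$ for the law of $Y$,
$$\begin{aligned}a_1=\mathrm{KL}(P\,\|\,\lambda\otimes P_Y)&\le\mathrm{KL}\big(P\,\|\,\lambda\otimes(\psi^2/z_m)\big)\\&=\mathbb E\log\frac{\psi(Y+X)\,z_m}{\psi(Y)\,z_{m+1}}=\Lambda_m-\Lambda_{m+1}.\end{aligned}$$
Since $\psi$ is a probability measure,
$$H(Y|X)\le H(Y)\le\mathbb E\log\frac1{\psi(Y)}\le\log\mathbb E\frac1{\psi(Y)}\le\log\frac1{z_{m+1}}.$$
So $\Delta\ge\Lambda_{m+1}$.

Proposition 10 now gives $\Lambda_{m+1}\le K(\Lambda_m-\Lambda_{m+1}+1)$, or equivalently
$$\Lambda_{m+1}-K\le\frac K{K+1}(\Lambda_m-K).$$
For $m=\lceil(K+1)L\rceil$ it follows that $\Lambda_m\le K+ne^{-L}\le2K$. Therefore
$$\log|\operatorname{Spec}_\varepsilon(\mu)|\le\Lambda_m+2m\log(1/\varepsilon)\ll tKL\ll t\,\Theta L^b.$$
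The first choice of $\Theta$ has $L\ll\log n$, and the second has $L\ll\log(3\kappa n)$. This proves Theorem 4. ∎

## 6. Proofs of Theorem 3 and Corollary 5

We use the standard way of passing to a spread subset. Given nonempty $A$ and $\kappa$, choose a coset $x+V$ maximizing $|A\cap(x+V)|\,[G:V]^\kappa$. Call $A'=A\cap(x+V)$ a **$\kappa$-piece** of $A$.

Comparison with the coset $G$ gives $|A'|\ge|G|^{-\kappa}|A|$. Comparison with the cosets contained in $x+V$ shows that $\mu_{A'-x}$ is $\kappa$-spread as a measure on $V$. Moreover, $\operatorname{Spec}_\varepsilon(A')$ is the preimage of the spectrum of this measure under the restriction map $\widehat G\to\widehat V$. So it is a union of cosets of $V^\perp$, and Theorem 4 applied to the group $V$ bounds their number.

*Proof of Theorem 3.* Let $u=C_1(t/\delta)^2\log^{2b}(2t/\delta)$, where $C_1=C_1(r)$ is large. Put $C=e^u$ and $n=\log|G|$.

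If $n\le u$, take $V=0$ and $x\in A$. Then $|A'|=1\ge|A|/C$ and $S=\widehat G=V^\perp$.

Otherwise let $\kappa=u/n$, and let $A'$ be a $\kappa$-piece of $A$. Then $|A'|\ge e^{-u}|A|$. By the second bound in Theorem 4, the number $M$ of cosets of $V^\perp$ in $S$ satisfies
$$\log M\ll tn\,\frac{\log^b(3u)}{\sqrt u}.$$
For $C_1$ large enough, this gives $\log M\le\delta n$. Finally, the $k$-fold sumset of $S$ has size at most $M^k|V^\perp|=M^{k-1}|S|$. ∎

*Proof of Corollary 5.* Let $\kappa=\sqrt{t\log^{b+1}n/n}$. We seek subsets of relative density $e^{-O(\kappa n)}$. If $\kappa>1$, singletons suffice. So assume $\kappa\le1$, which implies $t\le\kappa n$.

Repeatedly remove a $\kappa$-piece from what remains of $A$, until fewer than $\varepsilon|A|/2$ points are left. Each piece has size at least $\frac\varepsilon2e^{-\kappa n}|A|$. By the triangle inequality, some piece $A_1\subseteq x_0+V$ satisfies $\mathbb E_{\gamma\in B}|\widehat{\mu_{A_1}}(\gamma)|\ge\varepsilon/2$. Hence at least $\varepsilon|B|/4$ elements of $B$ lie in $\operatorname{Spec}_{\varepsilon/4}(A_1)$.

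By the first bound in Theorem 4, this spectrum is a union of $e^{O(\kappa n)}$ cosets of $V^\perp$. So some $B_1=B\cap(\gamma_0+V^\perp)$ has size at least $e^{-O(\kappa n)}|B|$.

On $A_1\times B_1$ we have $\gamma(x)=\gamma_0(x-x_0)\,\gamma(x_0)$. Each factor takes at most $r$ values. Let $A'\subseteq A_1$ be a largest level set of the first factor, and $B'\subseteq B_1$ a largest level set of the second. ∎
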